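\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\CP{\mathbb{CP}}
\def\ft{\mathfrak{t}}
\def\fk{\mathfrak{k}}
\def\U{\mathcal{U}}
\def\tall{\mathrm{tall}}
\def\SO{\mathrm{SO}}
\def\De{\Delta}
\def\om{\omega}

\begin{document}

\title{The classification of compact complexity one spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complexity one space is a $2n$-dimensional symplectic manifold with an effective Hamiltonian action of an $(n-1)$-dimensional torus. Such spaces underlie semitoric systems and their analogues in higher dimensions. Karshon and Tolman classified those whose reduced spaces are all two-dimensional, a condition which fails for every compact example whose fixed points are isolated. We remove this condition. A compact complexity one space is determined by its Duistermaat--Heckman function, its genus and its painting, and we describe which values of these invariants occur. The main step uses a family of integrable systems with a fixed torus action. We then determine which compact complexity one spaces lift to toric integrable systems, and give a Delzant-type K\"ahler model for every space of genus zero with locally constant painting. Finally, we prove that every compact monotone complexity one space is equivariantly symplectomorphic to a Fano manifold. In dimension six, this proves the Fine--Panov conjecture for manifolds with a Hamiltonian action of a two-torus.
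\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

An integrable system $(J,H)$ on a compact four-manifold, in which $J$ generates a circle action, consists of a Hamiltonian $\S^1$-space together with one more integral. The semitoric families of Le Floch and Palmer \cite{LFP,LFP2} keep the $\S^1$-space fixed and vary the integral, and their explicit examples start from a lift of the $\S^1$-space to a toric system. In this dimension the foundations are complete. Karshon \cite{Kar} classified the compact Hamiltonian $\S^1$-spaces, decided which of them lift to toric systems, and showed that all of them are K\"ahler.

In dimension $2n$ the circle is replaced by a torus of dimension $n-1$, and the underlying object is called a \emph{complexity one space}. Integrable systems on these spaces are the natural generalization of semitoric systems; see \cite{ST} and the survey \cite{Pal}. Here the foundations have been incomplete. Karshon and Tolman \cite{KT1,KT2,KT3} classified the \emph{tall} spaces, those for which no reduced space is a point. But a compact tall space has a fixed surface over each vertex of its moment polytope. So the classification does not apply to generic subtorus actions on toric manifolds, to the flag manifold of $\C^3$, or to Tolman's non-K\"ahler example \cite{Tol}. In dimension four it does not even cover the $\S^1$-space of the coupled angular momenta system.

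In this paper we classify all compact complexity one spaces, and we use the classification to answer the toric lifting question in every dimension. We also show that a monotone complexity one space is always a Fano manifold.

\subsection{Complexity one spaces and paintings}

Let $T$ be a torus of dimension $n-1$, with Lie algebra $\ft$ and lattice $\ft_\Z$. We take $\S^1=\R/\Z$, so that the rotation of $\C$ has moment map $\pi|z|^2$. A function on $\ft^*$ is \emph{integral affine} if it has the form $\alpha\mapsto\langle\alpha,v\rangle+c$ with $v\in\ft_\Z$ and $c\in\R$.

\begin{dfn}
A \emph{complexity one space} over an open set $\U\subset\ft^*$ is a $2n$-dimensional symplectic manifold $(M,\om)$ with a Hamiltonian $T$-action, effective on each component, whose moment map $\Phi\colon M\to\U$ is proper and has connected fibers. An \emph{isomorphism} is an equivariant symplectomorphism which intertwines the moment maps. By a \emph{compact} complexity one space we mean a compact and connected one over $\ft^*$.
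\end{dfn}

We write $\De=\Phi(M)$, and $M_O=\Phi^{-1}(O)$ for $O\subset\U$. A value $\alpha\in\De$ is \emph{short} if $\Phi^{-1}(\alpha)$ is a single orbit, and \emph{tall} otherwise. The same words apply to the orbits over $\alpha$. We denote the tall parts by $\De_\tall$ and $M_\tall$. Over a tall value, the reduced space $\Phi^{-1}(\alpha)/T$ is a closed oriented surface. Its area $\rho(\alpha)$, extended by zero to the short values, is the \emph{Duistermaat--Heckman function}.

A tall orbit is \emph{exceptional} if all nearby orbits in the same fiber of $\Phi$ have a strictly smaller stabilizer. The exceptional orbits form the \emph{skeleton} $S\subset M_\tall/T$. It comes with the map $\Phi\colon S\to\De_\tall$, and each of its points is labelled by its isotropy representation. An isomorphism of skeleta is a homeomorphism which preserves $\Phi$ and the labels.

\begin{dfn}[\cite{KT2}]
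A \emph{painting} is a continuous map $f$ from $S$ to a closed connected oriented surface $\Sigma$ such that $(\Phi,f)$ is injective. Paintings $f\colon S\to\Sigma$ and $f'\colon S'\to\Sigma'$ are \emph{equivalent} if they become homotopic through paintings after an isomorphism $S\to S'$ and an orientation preserving homeomorphism $\Sigma\to\Sigma'$.
\end{dfn}

If $M$ is compact, the short values form a union of facets of the polytope $\De$. Hence $M_\tall$ is a tall space over a convex open set, namely the intersection of the open half-spaces which these facets bound. By \cite{KT2}, there is then a fiberwise orientation preserving homeomorphism $(\Phi,f)\colon M_\tall/T\to\De_\tall\times\Sigma$, and $f|_S$ is well defined up to equivalence. We call it the \emph{painting of $M$}, and we call the genus of $\Sigma$ the \emph{genus of $M$}. The genus is zero as soon as there is a short value.

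\subsection{Main results}

\begin{thm}\label{thm:unique}
Two compact complexity one spaces are isomorphic if and only if they have the same moment polytope, the same Duistermaat--Heckman function, the same genus, and equivalent paintings.
\end{thm}

There is a matching existence statement, Theorem~\ref{thm:exist}. It says that a polytope, a function and a skeleton come from a compact complexity one space if and only if they satisfy explicit local conditions, and that every painting of the skeleton then occurs. Together the two theorems give a complete classification.

A \emph{toric lift} of $M$ is an invariant function $I$ such that $(\Phi,I)$ is the moment map of an effective action of $T\times\S^1$.

\begin{thm}\label{thm:lift}
Let $M$ be a compact complexity one space.
\begin{enumerate}[noitemsep]
\item $M$ has a toric lift if and only if it has genus zero and its painting is equivalent to one which takes at most two values.
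\item If $M$ has genus zero and its painting is equivalent to a locally constant one, then $M$ is isomorphic to an explicit K\"ahler quotient of an intersection of trinomial hypersurfaces in a complex vector space. In particular, $M$ has an invariant complex structure compatible with $\om$.
\end{enumerate}
\end{thm}

A symplectic manifold is \emph{monotone} if $[\om]=c_1(M)$ in real cohomology.

\begin{thm}\label{thm:fano}
Every compact monotone complexity one space is isomorphic to a smooth Fano variety, equipped with a holomorphic $T$-action and an invariant K\"ahler form in the anticanonical class.
\end{thm}

Fine and Panov \cite{FP} conjectured that a compact monotone six-manifold with a nontrivial Hamiltonian circle action is diffeomorphic to a Fano threefold. Theorem~\ref{thm:fano} proves this, up to equivariant symplectomorphism, when a two-torus acts. It says nothing about the case in which only a circle acts.

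\begin{rmk}
Here are the closest earlier results. For tall spaces, Theorems~\ref{thm:unique} and~\ref{thm:exist} are due to Karshon and Tolman, and we use their results. Without the assumption of tallness, they proved local uniqueness and classified the centered spaces \cite{KT1}, and they determined the topology of $M/T$ \cite{KT4}.

Toric lifts of tall spaces are the subject of work announced by Liu, Palmer and Tolman \cite{LPT}. Liu has studied colorings of the skeleton of a tall space \cite{Liu1} and toric lifts of maximally short spaces \cite{Liu2}. In the direction opposite to Theorem~\ref{thm:lift}(2), Charton, Kessler and Tolman \cite{CKT} show that K\"ahler complexity one spaces have trivial paintings.

Theorem~\ref{thm:fano} was proved for tall spaces by Charton, Sabatini and Sepe \cite{CSS}. Charton and Kessler \cite{CK} obtained the statement about diffeomorphism types for six-dimensional GKM actions. Topological properties of monotone spaces were established in \cite{LP,SS}.
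\end{rmk}

The difficulty in Theorem~\ref{thm:unique} is that an isomorphism of the tall parts need not extend, even continuously, to the short orbits. Near such an orbit each of the two spaces has a toric lift, so the isomorphism gives two toric lifts $I$ and $I'$ of the same space. We show that
\[
(\Phi,\ (1-s)I+sI'),\qquad 0\le s\le1,
\]
is a family of integrable systems whose singularities along the skeleton are non-degenerate and elliptic for every $s$. It is a local, higher-dimensional version of the fixed-$\S^1$ families of \cite{LFP}, with no degenerate times. Its action variables straighten the isomorphism along all strata of the skeleton at once. What remains is a problem about families of diffeomorphisms of $\S^2$. For that part we follow the method of Karshon and Tolman: we forget the symplectic form, apply Smale's theorem on the quotient, and restore the form by Moser's argument.

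\subsection{Structure of the paper}

Section~\ref{sec:prelim} recalls the local models and states the results that we use. Section~\ref{sec:aut} contains the main step, Proposition~\ref{prop:key}, on automorphisms of short models. The classification is proved in Section~\ref{sec:class}. We prove Theorem~\ref{thm:lift} in Section~\ref{sec:explicit} and Theorem~\ref{thm:fano} in Section~\ref{sec:fano}.

\section{Preliminaries on complexity one spaces}\label{sec:prelim}

\subsection{Local models}\label{sec:models}

The facts in this subsection can be found in \cite[Sections 5--7]{KT1} and \cite[Section 2]{ST}.

Let $p\in M$ have stabilizer $K$ of dimension $k$. Its \emph{isotropy representation} is the action of $K$ on the symplectic slice, which we identify with $\C^{k+1}$, with weights $\eta_0,\dots,\eta_k\in\fk^*$. There is a nonzero $\xi\in\Z^{k+1}$, unique up to sign, such that $K$ is identified with the kernel of the character $\prod\lambda_i^{\xi_i}$ of $(\S^1)^{k+1}$. A neighborhood of the orbit of $p$ is isomorphic to a neighborhood of the central orbit of the \emph{local model}
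\[
Y=T\times_K(\C^{k+1}\times\fk^0),\qquad
\Phi([t,z,\nu])=\Phi(p)+\sum x_i\eta_i+\nu,\qquad x_i=\pi|z_i|^2 .
\]
Here $\fk^0$ is the annihilator of $\fk$, and we have fixed a splitting $\ft^*=\fk^0\oplus\fk^*$. We call $\Phi(p)$ the \emph{center} of $Y$. The orbit of $p$ is short if and only if $\xi$ has entries of both signs.

The model is a toric manifold for the torus $T\times_K(\S^1)^{k+1}$. We split this torus as $T\times\S^1$, where $\S^1$ acts on $\prod z_i^{\xi_i}$ with weight one. This gives a toric lift $I$, and the image of $(\Phi,I)$ is a Delzant cone
\[
\Pi=\{(\alpha,y)\mid x_i=\ell_i(\alpha)+\xi_iy\ge0\text{ for all }i\},
\]
where the $\ell_i$ are integral affine. Other choices change $\Pi$ by a \emph{shear}, which adds an integral affine function of $\alpha$ to $y$, or by the \emph{reflection} $y\mapsto-y$. Put
\[
b_+(\alpha)=\min_{\xi_i>0}\frac{\ell_i(\alpha)}{\xi_i},\qquad
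b_-(\alpha)=\min_{\xi_i<0}\frac{\ell_i(\alpha)}{|\xi_i|},
\]
with $\min\emptyset=+\infty$. On the fiber over $\alpha$, the function $I$ ranges from $-b_+(\alpha)$ to $b_-(\alpha)$. Each finite endpoint is attained on a single orbit, the \emph{bottom} or \emph{top pole}.

An index is \emph{active} at $\alpha$ if it attains one of the two minima. Let $d_\pm(\alpha)$ be the sum of the $|\xi_i|$ over the indices active for $b_\pm$. The exceptional orbits are exactly the poles over tall values for which $d_\pm(\alpha)>1$. Moreover, $d_\pm(\alpha)=1$ if and only if $b_\pm$ is integral affine near $\alpha$.

If $p$ is tall, we choose $\xi\ge0$ and call the germ $b_p$ of $b_+$ at $\Phi(p)$ the \emph{profile} of $p$. Up to adding an integral affine function, it depends only on $\Phi(p)$ and the isotropy representation.

Suppose that an arbitrary toric lift is given near an exceptional or a short orbit. The extra circle preserves that orbit. By the normal form for toric actions, the lift therefore identifies a neighborhood with a local model and its lift as above. In particular, near an exceptional orbit $p$, the moment image is bounded by the graph of $-b_p$, up to a shear and a reflection.

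\subsection{Short models}\label{sec:short}

Let $Y$ be a short model. Its moment map is proper, and $\rho=b_++b_-$. The short values form the zero set of $\rho$, which is a union of facets of $\De$. The short orbits form a finite union of submanifolds of codimension four. If $\alpha$ is a short value of a complexity one space $M$, then by properness $M_U\cong Y_U$ for a short model $Y$ with center $\alpha$ and a convex neighborhood $U$ of $\alpha$.

The invariant function $w=\prod z_i^{\xi_i}$ maps $Y_\tall$ to $\CP^1$. On each fiber of $\Phi$, its modulus increases strictly with $I$ from $0$ to $\infty$. Hence
\[
(\Phi,w)\colon Y_\tall/T\longrightarrow\De_\tall\times\CP^1
\]
is a homeomorphism. Near a non-exceptional tall orbit, $Y$ is equivariantly diffeomorphic to the product of a toric $T$-manifold and a disk, in such a way that $\Phi$ comes from the first factor and $w$ is the coordinate on the second.

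Let $E_\pm=\{\alpha\in\De\mid d_\pm(\alpha)>1\}$; these sets are closed. The skeleton is the disjoint union of two \emph{sheets}: $S_+$, on which $w=0$, and $S_-$, on which $w=\infty$. The map $\Phi$ identifies $S_\pm$ with $E_\pm\cap\De_\tall$.

Let $U$ be a convex neighborhood of the center. For small $\varepsilon>0$, a point with $x_i=\varepsilon|\xi_i|$ for all $i$, close to the central orbit, has a tall moment value $\alpha_0\in U$. Every index with $\xi_i\ne0$ is active at $\alpha_0$. So along the segment from any $\alpha\in\De\cap U$ to $\alpha_0$, active indices stay active, and every point except possibly $\alpha$ is tall. It follows that
\begin{equation}\label{eq:star}
E_\pm\cap O\text{ is empty or star-shaped about }\alpha_0
\end{equation}
for every $O\subset U$ which contains the tall values of $U$. In particular, the nonempty sheets are the connected components of the skeleton over $U$.

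We call a short value \emph{special} if it belongs to $E_+\cup E_-$, and \emph{ordinary} otherwise. We use the same words for the orbit over it and for a model centered at it. The special values of any complexity one space form a closed set. An ordinary model has $\xi=(1,-1,0,\dots,0)$, and it has no exceptional orbits.

\begin{lm}\label{lem:model}
Let $Y$ and $Y'$ be short models with the same center, let $U$ be a convex neighborhood of the center, and let $\Psi$ be an isomorphism between their tall parts over $U$. After a shear and possibly a reflection, $\Pi'=\Pi$ and $\Psi(S_\pm)=S'_\pm$. In particular, there is an isomorphism $\theta\colon Y_U\to Y'_U$ such that $\theta^{-1}\Psi$ preserves each sheet.
\end{lm}

\begin{proof}
The map $\Psi$ sends components of the skeleton to components, so after a reflection $\Psi(S_\pm)=S'_\pm$. Let $\alpha\in U$ be tall. If $\alpha\in E_+$, the two bottom poles over $\alpha$ have the same profile. Otherwise $b_+$ and $b'_+$ are both integral affine near $\alpha$. Thus $b_+-b_+'$ is locally integral affine on the convex set $\De_\tall\cap U$, and hence integral affine. The same holds for $b_--b_-'$.

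The sum of these two differences is $\rho-\rho'=0$, so one shear makes both vanish. The cones now agree over $U$, so they are equal. A local model is determined, as a toric manifold, by its cone.
\end{proof}

\subsection{Tall spaces}

Consider a convex set $\De\subset\ft^*$, a function $\rho$ on $\De$, and a space $S$ with a map to $\De$, whose points are labelled by representations of subgroups of $T$. We will use the following condition at a point $\alpha\in\De$.

\begin{itemize}
\item[(T)] Near $\alpha$, the set $\De$ coincides with a Delzant cone. The fiber of $S$ over $\alpha$ is a finite set $\{p_1,\dots,p_r\}$. Each $p_j$ has a neighborhood isomorphic to a neighborhood of the central orbit in the skeleton of a tall model with center $\alpha$, whose moment image coincides with $\De$ near $\alpha$. The function $\rho-\sum_j b_{p_j}$ is integral affine near $\alpha$.
\end{itemize}

\begin{thm}[Karshon--Tolman \cite{KT2,KT3}]\label{thm:KT}
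Let $\U\subset\ft^*$ be open and convex.
\begin{enumerate}[noitemsep]
\item Two connected tall complexity one spaces over $\U$ are isomorphic if and only if they have the same moment image, Duistermaat--Heckman function and genus, and equivalent paintings.
\item The invariants of such a space satisfy \textup{(T)} at every point of $\De$. Conversely, suppose that $\De$ is convex and closed in $\U$, that $\rho>0$, that $S\to\De$ is proper, and that \textup{(T)} holds at every point. Then for every painting $f\colon S\to\Sigma$ there is a tall space over $\U$ with these invariants.
\end{enumerate}
\end{thm}

\subsection{Normal forms and isotopies}

We use three further results.
\begin{itemize}
\item \emph{The elliptic normal form} \cite{Eli,DM,MZ}. Let $F$ be an integrable system on a $2n$-manifold, and consider a compact orbit which is non-degenerate and has only elliptic components. On a neighborhood of this orbit there is an effective Hamiltonian action of an $n$-torus whose moment map differs from $F$ by a local diffeomorphism of $\R^n$.
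\item \emph{Orbit preserving maps} \cite{HS}. If a torus $G$ acts on a manifold, an equivariant diffeomorphism which maps each orbit to itself has the form $y\mapsto\gamma(y)\cdot y$, for a smooth invariant map $\gamma$ with values in $G$.
\item \emph{Invariant functions} \cite{Sch}. An invariant smooth function on a toric manifold is locally a smooth function of the moment map.
\end{itemize}

A \emph{$\Phi$-isotopy} is a smooth path of equivariant diffeomorphisms which preserve $\Phi$. It is generated by invariant vector fields which annihilate $\Phi$. Such fields are complete because $\Phi$ is proper, and they can be cut off and patched using invariant functions.

\begin{lm}\label{lem:moser}
Let $M$ be a complexity one space such that $M/T$ is simply connected. If an automorphism $\Psi$ of $M$ is $\Phi$-isotopic to the identity, then it is the time-one map of a time-dependent invariant Hamiltonian.
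\end{lm}

\begin{proof}
Let $\Psi_s$ be the isotopy, generated by $X_s$. The form $\beta_s=\int_0^s\Psi_u^*(\iota_{X_u}\om)\,du$ is invariant, vanishes on the orbits, and satisfies $d\beta_s=\Psi_s^*\om-\om$.

The forms $\om+t\,d\beta_s$, $0\le t\le1$, are symplectic; see \cite[Section 3]{KT1}. Indeed, they all have moment map $\Phi$, so it suffices to compare them on a symplectic slice. There they agree on the nonzero weight spaces. The remaining summand has real dimension at most two, and $\om$ and $\Psi_s^*\om$ give it the same orientation.

Moser's argument now gives $\Phi$-isotopies $\kappa_{s,t}$ with $\kappa_{s,t}^*(\om+t\,d\beta_s)=\om$. The path $\Psi_s\kappa_{s,1}$ consists of automorphisms and joins the identity to $\Psi\kappa_{1,1}$. Since $d\beta_1=0$, the path $\kappa_{1,t}$ also consists of automorphisms. So $\Psi$ is joined to the identity through automorphisms. The generating fields are dual to closed invariant one-forms which vanish on the orbits. These forms are exact because $M/T$ is simply connected.
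\end{proof}

Let $\SO(3)$ be the rotation group of $\CP^1$, and $\SO(2)$ the subgroup of maps $w\mapsto e^{i\tau}w$. Let $X$ be an open subset of a convex polyhedron, and let $A_0$, $A_\infty$, $C$ be closed subsets of $X$. We call a smooth family $(g_\alpha)_{\alpha\in X}$ of orientation preserving diffeomorphisms of $\CP^1$ \emph{adapted} if
\begin{itemize}[noitemsep]
\item for $c=0,\infty$, it has the form $g_\alpha(w)=e^{i\tau(\alpha)}w$ near each point of $A_c\times\{c\}$, and
\item $g_\alpha\in\SO(3)$ for $\alpha$ near $C$.
\end{itemize}
A homotopy is adapted if it is an adapted family over $X\times[0,1]$.

\begin{lm}\label{lem:smale}
Every adapted family is joined by an adapted homotopy to a family with values in $\SO(3)$.
\end{lm}

\begin{proof}
For $B\subset\{0,\infty\}$, let $\mathcal D_B$ be the group of orientation preserving diffeomorphisms which agree with some element of $\SO(2)$ near each point of $B$. By Smale's theorem \cite{Sm}, the inclusion $\mathcal D_B\cap\SO(3)\subset\mathcal D_B$ is a weak homotopy equivalence. This also holds for smooth families and smooth homotopies; see \cite{LW}. For $B=\emptyset$ it is the theorem for the sphere, and for a single point it is the theorem for the disk. For two points, the subgroup of maps equal to the identity near $0$ fibers over $\SO(2)$, by the rotation at $\infty$. The fiber is the group of compactly supported diffeomorphisms of an open annulus, whose components are contractible and indexed by the powers of the Dehn twist. The generating loop of $\SO(2)$ lifts to a path ending at the Dehn twist, so this subgroup is weakly contractible.

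Choose a locally finite triangulation of $X$, and let $L_0$, $L_\infty$, $L$ be the unions of the closed simplices which meet $A_0$, $A_\infty$, $C$. If the triangulation is fine enough, $g$ is adapted to these larger sets.

Suppose that $g$ takes values in $\SO(3)$ near $L$ and near the $(j-1)$-skeleton. Let $\sigma\not\subset L$ be a $j$-simplex, and put $B=\{c\mid\sigma\subset L_c\}$. Take a large closed disk in the interior of $\sigma$. A thin neighborhood of this disk retracts onto it, and meets neither $L$ nor any $L_c$ with $c\notin B$. On this neighborhood $g$ takes values in $\mathcal D_B$, and near the boundary of the disk it takes values in $\SO(3)$. We can therefore deform it into $\SO(3)$ within $\mathcal D_B$, keeping it fixed near the boundary of the disk. Cutting off the time parameter in the directions transverse to $\sigma$ gives an adapted homotopy on $X$. Induction on $j$ completes the proof.
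\end{proof}

\section{Automorphisms of short models}\label{sec:aut}

Throughout this section, $Y$ is a short model, $U$ is a convex open neighborhood of its center, and $O\subset U$ is an open set which contains all tall values in $U$. We fix an automorphism $\Psi$ of $Y_O$ which preserves each sheet. The set $O$ need not contain the center, and the set of short values in $O$ may have complicated topology. We need this generality in order to glue.

\begin{prop}\label{prop:key}
There is an open set $O'\subset O$, containing all tall and all special values in $O$, over which $\Psi$ is the time-one map of a time-dependent invariant Hamiltonian. If $Y$ is ordinary, one can take $O'=O$.
\end{prop}

\subsection{A family of integrable systems}

Let $Z\subset Y_O$ be the union of the exceptional orbits and the special short orbits. It is closed, and $\Psi$ maps each orbit in $Z$ to itself. Define
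\[
H_s=(1-s)I+s\,\Psi^*I,\qquad 0\le s\le1 .
\]

\begin{lm}\label{lem:elliptic}
For every $s$, each $T$-orbit in $Z$ is a non-degenerate orbit of $(\Phi,H_s)$ with only elliptic components.
\end{lm}

\begin{proof}
Let $p\in Z$ have stabilizer $K_p$. The coordinates on the slice at $p$ are those $z_i$ which vanish at $p$; in this proof, all sums are over these indices and $\xi$ is restricted to them. Since $\sum|\xi_i|\ge2$, the group $K_p$ fixes no nonzero vector of the slice. So for every invariant function $F$, there is $\zeta\in\ft$ such that $F-\langle\Phi,\zeta\rangle$ is critical at $p$. Its Hessian induces an invariant quadratic form $q_F$ on the slice. This form depends linearly on $F$, and is well defined modulo
\[
\fk_p=\Big\{\sum a_ix_i\ \Big|\ \sum a_i\xi_i=0\Big\}.
\]
We must show that $\fk_p$ and $q_{H_s}$ span a Cartan subalgebra of elliptic type. We have $q_I=\sum a_ix_i$ with $\sum a_i\xi_i=1$. After composing $\Psi$ with an element of $T$, we may assume that it fixes $p$. Then $q_{\Psi^*I}=q_I\circ d\Psi$.

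Suppose first that $p$ is short. Then $\xi$ has entries of both signs and $\sum|\xi_i|>2$. Hence the characters of $K_p$ on the coordinates are not real, and no two of them are equal or conjugate. The equivariant symplectic map $d\Psi$ is therefore diagonal and unitary on the slice. Thus $q_{H_s}=q_I$ modulo $\fk_p$, and the claim holds.

Now suppose that $p$ is an exceptional bottom pole, so that $\xi\ge0$. The common zero set of the forms in $\fk_p$ is the cone $\Gamma=\{x\in\R_{\ge0}\,\xi\}$. The form $q_I$ is positive on $\Gamma\setminus\{0\}$, and $d\Psi$ preserves $\Gamma$. So $q_{H_s}$ is positive on $\Gamma\setminus\{0\}$. By invariance, modulo $\fk_p$ we have
\[
q_{H_s}=a\sum\xi_ix_i+\operatorname{Re}\Big(c\prod z_i^{\xi_i}\Big),
\]
where $c=0$ unless $\sum\xi_i=2$. Positivity on $\Gamma\setminus\{0\}$ implies that this form is positive definite in the variables with $\xi_i\neq0$. This is clear if $c=0$ or if the monomial is a square. If the monomial is $z_0z_1$, both conditions say that $2\pi a>|c|$.

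The $x_i$ with $\xi_i=0$ belong to $\fk_p$. So the abelian algebra spanned by $\fk_p$ and $q_{H_s}$ contains a positive definite form, and hence lies in a unitary Lie algebra. Its dimension is the complex dimension of the slice, so it is a Cartan subalgebra of elliptic type. Top poles are treated in the same way, with the signs reversed.
\end{proof}

\begin{lm}\label{lem:special}
The map $\Psi$ is $\Phi$-isotopic to a map which, near each orbit of $Z$, acts on $w$ by $w\mapsto e^{2\pi i\tau(\Phi)}w$ for some smooth function $\tau$.
\end{lm}

\begin{proof}
\textbf{Step 1: action variables.}
Regard $s$ as the momentum coordinate of $T^*\S^1$. By Lemma~\ref{lem:elliptic}, we can apply the elliptic normal form to the system $(\Phi,s,H_s)$ on $Y\times T^*\S^1$, near each orbit of $Z$ and each $s\in[0,1]$. The integral components of $(\Phi,s)$ have periodic flows, so they generate a subtorus of the resulting torus. We thus obtain local toric lifts $I_s$ of $Y$, depending smoothly on $s$, which are functions of $(\Phi,H_s)$.

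After a shear and a change of sign, we may assume that $(\Phi,I_s)$ has the same local image as $(\Phi,I)$, with $S_+$ at the bottom and $S_-$ at the top. At an exceptional orbit this follows from Section~\ref{sec:models}. At a short orbit it follows from Lemma~\ref{lem:model}, applied to the identity map. We use these statements on $Y\times T^*\S^1$, so that the normalization is smooth in $s$.

The normalized function is unique. Near a bottom pole, $I_s+b_+(\Phi)$ is the area enclosed by a level curve of $H_s$ in the reduced space. Near a top pole, the same is true of $b_-(\Phi)-I_s$. Near a short orbit both descriptions hold. Hence the local functions patch to a smooth family of toric lifts $I_s$ near $Z$, with $I_0=I$ and $I_1=\Psi^*I$.

\textbf{Step 2: conjugating the actions.}
Let $\varphi^s_t$ be the flow of $I_s$, and let $u_s=\partial_sI_s$. The area enclosed by the curve $I_s=c$ in a reduced space does not depend on $s$. Differentiating in $s$ shows that $\int_0^1u_s\circ\varphi^s_t\,dt=0$ on the regular curves, and hence everywhere by continuity. Consequently the invariant function
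\[
f_s=\int_0^1t\,u_s\circ\varphi^s_t\,dt
\]
satisfies $X_{I_s}f_s=u_s$, that is, $X_{f_s}I_s=-\partial_sI_s$.

Multiply $f_s$ by an invariant cutoff function equal to $1$ near $Z$, and let $\kappa_s$ be the resulting Hamiltonian flow. It maps each orbit of $Z$ to itself, so $I_s\circ\kappa_s=I$ near $Z$. Replacing $\Psi$ by $\Psi\kappa_1$, we may assume that $\Psi^*I=I$ near $Z$.

\textbf{Step 3: removing the twist.}
Near $Z$, the map $\Psi$ now commutes with $T\times\S^1$ and preserves each of its orbits. By \cite{HS}, it acts on $w$ by $w\mapsto e^{2\pi i\sigma}w$, where $\sigma$ is a smooth $(T\times\S^1)$-invariant function with values in $\R/\Z$.

The map $Z/T\to O$ is proper and has finite fibers. So there is an arbitrarily fine invariant partition of unity $(\chi_j)$ near $Z$ whose members are locally functions of $\Phi$. Indeed, a bump function of $\Phi$ with small support splits, near $Z$, into one piece for each point of a fiber. Take the partition so fine that $\sigma$ stays within $1/8$ of a constant $\sigma_j$ on the support of $\chi_j$. Put $\delta=\sum\chi_j(\sigma_j-\sigma)$, using the small real lifts of the differences. Then $\tau=\sigma+\delta$ is locally a smooth function of $\Phi$. Composing $\Psi$ with the time-one flow of $\delta X_I$, cut off away from $Z$, gives the required map.
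\end{proof}

\subsection{Ordinary models}

If $Y$ is ordinary, we can write $T=\S^1\times T_0$ and $Y=\C^2\times Y_0$. Here $\S^1$ acts diagonally on $\C^2$, and $Y_0$ is a toric $T_0$-manifold with moment map $\Phi_0$. Then $\Phi=(\pi|z|^2,\Phi_0)$ and $w=z_0/z_1$.

\begin{lm}\label{lem:ordinary}
If $Y$ is ordinary, $\Psi$ is $\Phi$-isotopic to a map which, near each short orbit of $Y_O$, acts on $w$ by an element of $\SO(3)$ depending smoothly on $\Phi$.
\end{lm}

\begin{proof}
Let $\delta_t(z,y)=(tz,y)$. The maps $\delta_t^{-1}\Psi\delta_t$, $0<t\le1$, are defined over a neighborhood of the short values in $O$. They are equivariant and preserve $\Phi$. They extend smoothly to $t=0$, where we obtain a map $(z,y)\mapsto(A(y)z,\Psi_0(y))$ with $A(y)$ linear. This linear map commutes with $\S^1$ and preserves $|z|$, so it is unitary. It is also invariant under $T_0$, so it is a smooth function of $\Phi_0$. It remains to cut off the generator of this isotopy by a function of $\Phi$.
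\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

Let $\Psi_1$ be the map given by Lemma~\ref{lem:special} if $Y$ is special, and by Lemma~\ref{lem:ordinary} if $Y$ is ordinary. For tall $\alpha\in U$, let $g_\alpha$ be the map of $\CP^1$ which it induces on the reduced space. These maps form a smooth family of diffeomorphisms: this is clear away from the exceptional orbits, and near them the maps are rotations.

Let $C$ be the set of special values in $O$ if $Y$ is special, and the set of all short values in $O$ if $Y$ is ordinary. A neighborhood of a short orbit contains entire fibers of $\Phi$. Therefore $g$ extends smoothly, with values in $\SO(3)$, over a neighborhood of $C$ in $\De\cap O$. Let $X$ be the union of this neighborhood and $\De_\tall\cap U$. Put $A_0=E_+\cap X$ and $A_\infty=E_-\cap X$. The family $g$ is adapted.

By Lemma~\ref{lem:smale}, an adapted homotopy deforms $g$ to a family $g'$ with values in $\SO(3)$. This family has values in $\SO(2)$ near $A_0\cup A_\infty$. By \eqref{eq:star}, the homotopy $g'_{(1-s)\alpha+s\alpha_0}$ is also adapted. It ends at the constant $g'_{\alpha_0}$, which we join to the identity in $\SO(2)$ if $Y$ is special, and in $\SO(3)$ otherwise. We have obtained an adapted homotopy $g^s$ from $g$ to the identity.

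If $Y$ is ordinary, put $O'=O$. If $Y$ is special, then $C\subset A_0\cup A_\infty$, so all the $g^s$ take values in $\SO(2)$ on some neighborhood of $C$. In that case, obtain $O'$ from $O$ by removing the short values outside this neighborhood.

The vector fields on $\CP^1$ which generate $g^s$ lift to smooth invariant vector fields on $Y_{O'}$ which annihilate $\Phi$. It suffices to find such lifts locally and to patch them.
\begin{itemize}[noitemsep]
\item Near a non-exceptional tall orbit, use the product structure of Section~\ref{sec:short}.
\item Near an exceptional orbit, or a short orbit of a special model, use $X_I$ multiplied by a smooth function of $\Phi$.
\item Near a short orbit of an ordinary model, use the action of $\mathfrak{su}(2)$ on $\C^2$, with coefficients depending smoothly on $\Phi$.
\end{itemize}
Integrating, we find that $\Psi$ is $\Phi$-isotopic over $O'$ to a map which preserves every orbit. By \cite{HS}, this map is $y\mapsto\gamma(y)\cdot y$ for a smooth invariant map $\gamma\colon Y_{O'}\to T$.

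The tall part of $Y_{O'}/T$ is the product of a convex set and a sphere. Every loop in $Y_{O'}/T$ lifts to $Y_{O'}$, where it can be pushed off the short orbits. Hence $Y_{O'}/T$ is simply connected. So $\gamma$ has a smooth invariant logarithm, and $\Psi$ is $\Phi$-isotopic to the identity over $O'$. Lemma~\ref{lem:moser} completes the proof. \qed

\section{The classification}\label{sec:class}

\subsection{Uniqueness}

The next statement requires neither compactness nor convexity.

\begin{thm}\label{thm:extend}
Let $M$ and $M'$ be complexity one spaces over an open set $\U$. If $M_\tall$ and $M'_\tall$ are isomorphic, then $M$ and $M'$ are isomorphic.
\end{thm}

\begin{proof}
Both moment images are the closure in $\U$ of the set of tall values, so the two spaces have the same short values. Each short value $\alpha$ has a convex neighborhood $U$ over which both spaces are short models with center $\alpha$. By Lemma~\ref{lem:model} the two models are isomorphic. In particular, the spaces have the same special values.

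We first describe one step of the construction. Let $\Psi\colon M_V\to M'_V$ be an isomorphism, where $V$ is an open set containing all tall values. Let $\alpha$ and $U$ be as above, and let $Q\subset U$ be compact. Lemma~\ref{lem:model} gives an isomorphism $\theta\colon M_U\to M'_U$ such that $\theta^{-1}\Psi$ preserves the sheets. Apply Proposition~\ref{prop:key} with $O=V\cap U$. It shows that over $O'$, the map $\theta^{-1}\Psi$ is the time-one map of an invariant Hamiltonian $f_s$.

Choose a smooth function $\chi$ on $\U$ which vanishes near $Q$ and equals $1$ outside a compact subset of $U$. Let $\kappa$ be the time-one map of $\chi(\Phi)f_s$ over $O'$. Hamiltonian flows of invariant functions preserve $\Phi$. Hence $\theta\kappa$ agrees with $\Psi$ where $\chi$ is locally $1$, and with $\theta$ where $\chi$ is locally $0$. The three maps $\Psi$, $\theta\kappa$ and $\theta$ thus define an isomorphism over
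\[
V'=\big(V\setminus\operatorname{supp}(1-\chi)\big)\ \cup\ O'\ \cup\ \operatorname{int}\chi^{-1}(0).
\]
The set $V'$ contains $Q$, all tall values, and all special values in $V$. If $\alpha$ is ordinary, it contains $V$. Nothing has changed outside $U$.

Now start from an isomorphism of the tall parts. Cover the closed set of special values by compact sets $Q_j\subset U_j$, where the $U_j$ are as above and form a locally finite family. Apply the step to each $Q_j$ in turn. Near any point only finitely many changes occur. So we obtain an isomorphism over an open set which contains all tall and all special values. The remaining short values form a closed set of ordinary values. We repeat the construction for this set, using ordinary models. The domain now never shrinks, and the result is an isomorphism $M\to M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Isomorphic spaces have the same invariants. Conversely, if the invariants agree, then $M_\tall$ and $M'_\tall$ are tall spaces over the same convex open set. They are isomorphic by Theorem~\ref{thm:KT}(1), and Theorem~\ref{thm:extend} applies.
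\end{proof}

\subsection{Existence}

\begin{thm}\label{thm:exist}
Let $\De\subset\ft^*$ be a convex polytope with nonempty interior, and let $\rho\colon\De\to[0,\infty)$ be continuous. Let $S$ be a labelled space with a proper map to $\{\rho>0\}$, and let $f\colon S\to\Sigma$ be a painting. These are the invariants of a compact complexity one space if and only if the following conditions hold.
\begin{enumerate}[noitemsep]
\item Condition \textup{(T)} holds at every point where $\rho>0$.
\item Over a neighborhood of each zero $\alpha$ of $\rho$, the data $(\De,\rho,S)$ are isomorphic to those of a short model with center $\alpha$.
\item If $\rho$ has a zero, then $\Sigma$ is a sphere.
\end{enumerate}
\end{thm}

\begin{proof}
Necessity follows from Theorem~\ref{thm:KT}(2) and Section~\ref{sec:short}. Conversely, by condition~2 the zero set of $\rho$ is a union of facets. So $\{\rho>0\}$ is the intersection of $\De$ with a convex open set, and Theorem~\ref{thm:KT}(2) gives a tall space $M_0$ with the prescribed invariants. We regard it as a space over $V_0=\ft^*\setminus\{\rho=0\}$.

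Cover the zero set by convex open sets $U_1,\dots,U_r$, such that over $U_j$ the data are those of a short model $Y_j$ whose center lies in $U_j$. By \eqref{eq:star}, moving each sheet along the segments to $\alpha_0$ deforms any painting of the skeleton of $Y_j$ over $U_j$, through paintings, to one which is constant on each sheet. If both sheets are nonempty, the two constants are distinct. Hence all paintings of this skeleton with values in a sphere are equivalent. By Theorem~\ref{thm:KT}(1), the tall part of $Y_j$ over $U_j$ is isomorphic to the restriction of $M_0$.

Suppose that $M_0$ has been extended to a complexity one space $M_{j-1}$ over $V_{j-1}=V_0\cup U_1\cup\dots\cup U_{j-1}$, with the same tall part. By Theorem~\ref{thm:extend}, the spaces $M_{j-1}$ and $Y_j$ are isomorphic over $V_{j-1}\cap U_j$. Glue $(Y_j)_{U_j}$ to $M_{j-1}$ by such an isomorphism. We glue along full preimages of an open set, so the result is Hausdorff and its moment map to $V_j$ is proper. The space $M_r$ is defined over $\ft^*$ and has moment image $\De$. It is therefore compact, and it has the required invariants.
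\end{proof}

\section{Explicit models and toric lifts}\label{sec:explicit}

In this section $M$ is compact of genus zero, and its painting is represented by a locally constant map $f\colon S\to\CP^1$. The skeleton has finitely many components. So we can choose distinct points $c_1,\dots,c_m\in\CP^1$, with $m\ge2$, which include all values of $f$. Put $S_j=f^{-1}(c_j)$. The map $\Phi$ is proper and injective on each $S_j$.

We encode these data by concave functions, which are the symplectic counterpart of the divisorial polytopes of Ilten and S\"u{\ss} \cite{IS}. The equations below are those of the Cox rings of rational varieties of complexity one \cite{HH}, combined with Delzant's construction \cite{Del}.

\subsection{Concave functions}

\begin{lm}\label{lem:psi}
There are concave piecewise affine functions $\psi_1,\dots,\psi_m$ on $\De$, with sum $\rho$, which have the following form up to adding integral affine functions.
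\begin{enumerate}[noitemsep]
\item Near a tall value $\alpha$, we have $\psi_j=b_p$ if a point $p\in S_j$ lies over $\alpha$, and $\psi_j=0$ if there is no such point.
\item Near a short value, two of the $\psi_j$ are the functions $b_+$ and $b_-$ of the local model, and the others are zero.
\end{enumerate}
\end{lm}

\begin{proof}
The germs prescribed in the first item agree at nearby points up to integral affine functions, by Section~\ref{sec:models}. Since $\De_\tall$ is convex, they come from a function $\psi_j$ on $\De_\tall$. This function is locally concave, hence concave. By (T), the difference $\rho-\sum\psi_j$ is integral affine, and we add it to $\psi_1$.

Near a short value, each nonempty sheet is connected, so it lies in a single $S_j$. If both sheets are nonempty, they lie in different $S_j$, because both have a point over $\alpha_0$. If a sheet is empty, the corresponding function $b_\pm$ is integral affine. This proves the second item, and shows that $\psi_j$ extends to $\De$.
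\end{proof}

\subsection{The model}

Write
\[
\psi_j=\min_{i\in A_j}\ \ell_i/\xi_i ,
\]
with one index $i$ for each maximal domain of linearity. Here $\xi_i$ is a positive integer, $\ell_i$ is integral affine with linear part $v_i$, and $(v_i,\xi_i)$ is primitive. Let $A_0$ index the facets of $\De$ which are not short, and for $i\in A_0$ let $\ell_i\geq0$ be the primitive integral affine inequality of the facet. Let $A$ be the disjoint union of $A_0,\dots,A_m$.

On the space of pairs $(\alpha,y)\in\ft^*\times\R^m$ with $\sum y_j=0$, define
\[
x_i=\ell_i(\alpha)\quad(i\in A_0),\qquad x_i=\ell_i(\alpha)+\xi_iy_j\quad(i\in A_j,\ j\geq1),
\]
and let $\mathcal P$ be the set on which all $x_i$ are nonnegative. Its projection to $\ft^*$ is convex, contains $\De$, and coincides with $\De$ near each boundary point of $\De$, by Lemma~\ref{lem:psi}. So the projection is $\De$. The fiber over $\alpha$ is the simplex $\{y_j\ge-\psi_j(\alpha),\ \sum y_j=0\}$, whose edges have lattice length $\rho(\alpha)$.

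The linear parts of the $x_i$ define a surjective homomorphism
\[
(\S^1)^A\longrightarrow G=T\times\big((\S^1)^m/\S^1\big).
\]
Let $N$ be its kernel, and let $\widehat T$ be the preimage of $T$. The group $\widehat T$ consists of the elements which multiply all the monomials
\[
P_j(z)=\prod_{i\in A_j}z_i^{\xi_i},\qquad 1\le j\le m,
\]
by the same factor. Let $\Lambda\subset\C^A$ be the set of $z$ such that $\pi|z_i|^2=x_i(\alpha,y)$ for all $i$ and some $(\alpha,y)\in\mathcal P$. It is a compact level set of the moment map of $N$.

Finally, let $\lambda_j$ be a nonzero linear form on $\C^2$ which vanishes at $c_j$, and set
\[
W=\{z\in\C^A\mid \text{there is }u\in\C^2\text{ with }P_j(z)=\lambda_j(u)\text{ for all }j\},
\qquad \widehat M=(W\cap\Lambda)/N .
\]
The set $W$ is invariant under $\widehat T$. It is defined by $m-2$ trinomial equations, which express the remaining $P_j$ as linear combinations of any two of them. The torus $T=\widehat T/N$ acts on $\widehat M$, with moment map $\alpha$.

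\begin{prop}\label{prop:explicit}
The space $\widehat M$ is a compact K\"ahler complexity one space, and it is isomorphic to $M$.
\end{prop}

\begin{proof}
\textbf{Smoothness.}
Let $z\in W\cap\Lambda$ lie over $\alpha$. We show that $W$ is smooth at $z$ and that $N$ acts freely at $z$. The second property holds if the linear parts of the $x_i$ which vanish at $z$ form part of a basis of the lattice of $G$. Note that $P_j(z)=0$ exactly when $y_j=-\psi_j(\alpha)$. So $\alpha$ is short if and only if all $P_j$ vanish. Otherwise $u\neq0$, and at most one of them vanishes.

Suppose that $\alpha$ is tall. The nonvanishing monomials involve disjoint sets of variables and have nonzero differentials, so the equations of $W$ are independent at $z$. The vanishing $x_i$ are those of the facets of $\De$ through $\alpha$, together with the active indices of at most one $\psi_j$. By Lemma~\ref{lem:psi} and (T), they are the defining functions of a Delzant cone in the variables $(\alpha,y_j)$, or in $\alpha$ alone. So their linear parts form part of a basis.

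Suppose that $\alpha$ is short. Number the functions so that $\psi_3,\dots,\psi_m$ are integral affine near $\alpha$. For $j\ge3$ there is then a single active index $i_j\in A_j$, and $\xi_{i_j}=1$. Thus $P_j$ is $z_{i_j}$ times a function which does not vanish at $z$. The equations which express $P_j$ in terms of $P_1$ and $P_2$ can be solved for the $z_{i_j}$, so $W$ is smooth. Next, use the equations $x_{i_j}=0$ and $\sum y_j=0$ to eliminate $y_2,\dots,y_m$; this can be done over the integers. The other vanishing $x_i$ become the defining functions of the cone $\Pi$ of the short model of $M$, up to a shear and a reflection. So again all the linear parts form part of a basis.

It follows that $\widehat M$ is a compact K\"ahler manifold. Its complex dimension is $|A|-(m-2)-\dim N=n$.

\textbf{Reduced spaces.}
Fix a tall value $\alpha$. On the fiber of $\Lambda$ over $\alpha$, the modulus $|P_j|$ is a strictly increasing function of $y_j$, which vanishes at $y_j=-\psi_j(\alpha)$ and is unbounded. Since $\sum\psi_j(\alpha)>0$, each point of $\CP^{m-1}$ therefore determines a unique $y$ with $\sum y_j=0$. So $[P_1:\dots:P_m]$ identifies the quotient of this fiber by $\widehat T$ with $\CP^{m-1}$. The reduced space of $\widehat M$ is the line parametrized by $[u]\in\CP^1$.

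For generic $\alpha$, the ambient quotient is a toric orbifold whose moment polytope is the simplex above. Its coordinate lines have area $\rho(\alpha)$, and hence so does every line. Over a short value there is one orbit. Over an interior value there are points with all $z_i\neq0$, so $T$ acts effectively. Thus $\widehat M$ is a complexity one space of genus zero, with moment polytope $\De$ and Duistermaat--Heckman function $\rho$. The map $(\alpha,[u])$ trivializes its tall quotient.

\textbf{The painting.}
Near a tall orbit, $\widehat M$ is cut out of the smooth part of the toric space $\Lambda/N$ by $T$-invariant holomorphic functions with independent differentials. Its normal space is thus a trivial representation of the stabilizer. The isotropy representation is therefore read off from the vanishing coordinates $z_i$.

If $[u]$ is none of the $c_j$, only coordinates indexed by $A_0$ vanish, and the orbit is not exceptional. If $[u]=c_j$, the isotropy representation is that of the tall model whose cone is $\{(\alpha,y_j)\mid\alpha\in\De,\ y_j\ge-\psi_j(\alpha)\}$ near the given point. By Lemma~\ref{lem:psi}, this orbit is exceptional exactly when a point of $S_j$ lies over $\alpha$, and the two labels then agree. So the skeleton of $\widehat M$ is isomorphic to $S$, and its painting is $f$. Theorem~\ref{thm:unique} now gives $\widehat M\cong M$.
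\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The second statement is Proposition~\ref{prop:explicit}. If the painting takes at most two values, we can choose $m=2$. Then $W=\C^A$, and $\widehat M$ is toric for $G=T\times\S^1$.

Conversely, suppose that $M$ has a toric lift $I$. Each tall reduced space is a sphere, on which the extra circle acts by rotation. A continuous section of the toric moment map provides an angle coordinate. Together with $I$, rescaled on each fiber to range over $[0,1]$, it trivializes $M_\tall/T$. The extra circle preserves the exceptional orbits, so they lie at the two poles.
\end{proof}

\begin{example}
For the monotone flag manifold of $\C^3$, the polytope $\De$ is a hexagon all of whose facets are short. The skeleton consists of three disjoint open segments, which project to the long diagonals. Here $m=3$ and, after rescaling the $\lambda_j$,
\[
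W=\{z_1z_2+z_3z_4+z_5z_6=0\}\subset\C^6 .
\]
We recover the flag manifold as a hypersurface in $\CP^2\times\CP^2$. There are three exceptional orbits over the center of $\De$, so there is no toric lift.
\end{example}

\section{Monotone spaces}\label{sec:fano}

Let $M$ be a compact monotone complexity one space. After adding a constant to $\Phi$, the equivariant class of $\om$ equals the equivariant first Chern class. Restricting this equality to the orbit of a point $p$, with stabilizer $K$ and weights $\eta_i$, gives the familiar formula
\begin{equation}\label{eq:weights}
\Phi(p)|_{\fk}=-\sum\eta_i .
\end{equation}
At a fixed point, this says that $0$ lies in the interior of the cone with apex $\Phi(p)$ spanned by the weights. The polytope $\De$ is the intersection of these cones, so $0$ is an interior point of $\De$. In particular, the segment from any tall value to $0$ consists of tall values.

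\begin{lm}\label{lem:radial}
The painting of $M$ is equivalent to a locally constant painting.
\end{lm}

\begin{proof}
Let $p$ be an exceptional orbit, and choose $\xi\ge0$ in its local model. The relations among the weights are the multiples of $\xi$. So by \eqref{eq:weights}, the points of the model over $(1-s)\Phi(p)$ are those with
\[
x_i=s+t\,\xi_i\quad\text{for all }i,\text{ for some }t\in\R .
\]
For small $s>0$, the pole corresponds to $t=-s/\max\xi_i$. The coordinates which vanish there are those for which $\xi_i$ is maximal. If $\max\xi_i\ge2$, the sum of these $\xi_i$ is greater than $1$. If $\max\xi_i=1$, this sum is $\sum\xi_i$, which is greater than $1$ because $p$ is exceptional. In both cases the pole is exceptional. Thus the path $s\mapsto(1-s)\Phi(p)$ lifts to $S$ for small $s\geq0$, starting at $p$.

The map $\Phi\colon S\to\De_\tall$ is proper and locally injective. Over a small neighborhood of any value, $S$ is therefore a finite disjoint union of open pieces, each of which is embedded by $\Phi$ as a relatively closed set. This has three consequences.
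\begin{itemize}[noitemsep]
\item A lift on a half-open interval extends to the endpoint. So the lift $r_s(p)$ exists for all $s\in[0,1]$.
\item Two lifts of the same path which meet at one time are equal.
\item The point $r_s(p)$ depends continuously on $(s,p)$. To see this, cover the path by finitely many such neighborhoods; nearby lifts pass through the same sequence of pieces.
\end{itemize}

Let $f$ be the painting of $M$. If $p\ne p'$ lie over the same value, then $r_s(p)\neq r_s(p')$ also lie over the same value. Hence $f\circ r_s$ is a homotopy of paintings. The map $r_1$ takes its values in the finite fiber of $S$ over $0$, so $f\circ r_1$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
We first check that the genus $g$ is zero. This is automatic if there is a short value. For tall spaces we recall the argument of Sabatini and Sepe \cite{SS}. The function $\rho$ is concave by (T), so it attains its minimum at a vertex of $\De$. The fiber over this vertex is a fixed surface $\Sigma$ of genus $g$. Its normal bundle splits into line bundles $L_i$, one for each edge at the vertex. By the Duistermaat--Heckman theorem, the derivative of $\rho$ along the corresponding edge is $-\deg L_i$. These derivatives are nonnegative, so
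\[
0<\int_\Sigma\om=\langle c_1(M),[\Sigma]\rangle=2-2g+\sum\deg L_i\le2-2g .
\]
Thus $g=0$.

By Lemma~\ref{lem:radial} and Theorem~\ref{thm:lift}(2), there is an invariant complex structure on $M$ for which $\om$ is K\"ahler. Since $[\om]=c_1(M)$, the anticanonical bundle is positive. By Kodaira's embedding theorem, $M$ is a smooth Fano variety.
\end{proof}

\end{document}
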